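\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Per}{Per}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\dlog}{dlog}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{Unlikely intersections for punctured torus bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible algebraic curve in the Markov surface contains infinitely many inequivalent fibre groups of hyperbolic punctured torus bundles, with systole bounded below, if and only if it is an Earle slice. This is a Kleinian counterpart of the dynamical Andr\'e--Oort theorem for curves. It follows from a Manin--Mumford theorem for the periodic points of all pseudo-Anosov maps of bounded type taken together. We attach an adelic divisor to every measured lamination and study the curves on which two of the resulting heights are simultaneously small.
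\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The Markov surface}
Let $S$ be the affine surface
\[ x^2+y^2+z^2=xyz. \]
Its complex points are the characters of those representations of the fundamental group of the once-punctured torus in $\SL_2(\C)$ for which the puncture has trace $-2$. A primitive vector $\gamma\in\Z^2$ determines a simple closed curve, hence a trace function $x_\gamma=x_{-\gamma}$ on $S$. The coordinates $x,y,z$ correspond to $(1,0),(0,1),(1,1)$.

Let $\Gamma$ be the group of automorphisms $g=(M,\chi)$ of $S$ given by
\[ x_{M\gamma}(g\rho)=\chi(\gamma)\,x_\gamma(\rho),\qquad M\in\PGL_2(\Z),\quad \chi\in\operatorname{Hom}(\Z^2,\{\pm1\}). \]
Two points are \emph{equivalent} if they lie in the same $\Gamma$-orbit. We call $g$ \emph{loxodromic} if $M$ has an eigenvalue of modulus $>1$. Then $M^2$ is conjugate to a word $\mathsf L^{k_1}\mathsf R^{k_2}\cdots\mathsf R^{k_{2s}}$ with positive exponents in
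$\mathsf L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and
$\mathsf R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.
The \emph{type} of $g$ is $\max k_i$. It does not change under conjugation or iteration.

A point $\rho$ is \emph{fibred} if it is discrete, faithful and fixed by a loxodromic element. The fibred points are the fibre groups of hyperbolic punctured torus bundles over the circle. The \emph{systole} of $\rho$ is the infimum of the lengths of closed geodesics in $\mathbf H^3/\rho$.

\subsection{Curves with many fibred points}
Fibred points are rigid and algebraic. In Sullivan's dictionary they are analogues of postcritically finite maps. The Andr\'e--Oort problem for them is to find the algebraic curves that contain infinitely many. Symmetry is one source of examples. We call \emph{Earle slices} the images under $\Gamma$ of the irreducible curves $\{x=y\}$ and $\{2z=xy\}$ of $S$ (compare \cite{Ear}). Each is fixed pointwise by an element of $\Gamma$ whose matrix is a reflection.

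\begin{bigthm}\label{A}
For an irreducible algebraic curve $C\subset S_\C$, the following are equivalent.
\begin{enumerate}
\item For some $\eps>0$, the curve $C$ contains infinitely many pairwise inequivalent fibred points of systole at least $\eps$.
\item $C$ is an Earle slice.
\end{enumerate}
\end{bigthm}

We deduce this from a statement in which discreteness is not assumed. Let $\Per_N$ be the set of points of $S(\C)$ fixed by at least one loxodromic element of type at most $N$.

\begin{bigthm}\label{B}
Let $C\subset S_\C$ be an irreducible algebraic curve that contains infinitely many pairwise inequivalent points of $\Per_N$, for some $N$. Then $C$ is an Earle slice, or a component of $\{x_\gamma=2\cos\pi r\}$ for some primitive $\gamma$ and some $r\in\Q\setminus\Z$.
\end{bigthm}

The automorphism in Theorem \ref{B} varies with the point, through infinitely many conjugacy classes and through all their conjugates. The canonical height of one automorphism is therefore not enough. We construct a height $h_\xi\ge0$ on $S(\overline\Q)$ for every measured lamination, that is, for every nonzero $\xi\in\R^2$ up to sign. We call $\xi$ \emph{irrational} if its slope is irrational.

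\begin{bigthm}\label{Cthm}
Let $C\subset S$ be an irreducible curve over $\overline\Q$. Let $\xi,\eta\in\R^2$ be linearly independent, with $\xi$ irrational. Suppose that $h_\xi+h_\eta$ tends to $0$ along a sequence of distinct points of $C(\overline\Q)$.
\begin{enumerate}
\item If $\eta$ is irrational, some element of $\Gamma$ fixes $C$ pointwise and sends $\R\eta$ to $\R\xi$.
\item If $\eta$ is proportional to a primitive vector $\gamma$, then $x_\gamma$ is constant on $C$.
\end{enumerate}
\end{bigthm}

\subsection{The counterexample of Dehn fillings}
The bounds on the systole and on the type cannot be removed. Put $w=\mathsf L\mathsf R^2\mathsf L^3$ and $a=(1,0)$. Since $\mathsf Ra=a$, the fibred points of the monodromies $w\mathsf R^n$ all lie on the curve $x_{wa}^2=x_a^2$. For $n\ge4$ the periodic sequence $(1,2,3,n)$ differs from its reverse, so no reflection exchanges the two end invariants of these points. Hence they lie on no Earle slice. The bundles in this example are Dehn fillings of a single manifold.

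Theorem \ref{A} says that on a curve which is not an Earle slice, the systole tends to $0$ along every sequence of inequivalent fibred points. We do not classify the curves that carry such degenerating sequences.

\subsection{Earlier work}
The Andr\'e--Oort problem for postcritically finite maps was posed by Baker and DeMarco \cite{BD}. For curves it was solved by Favre and Gauthier \cite{FG} for polynomials, and by Ji and Xie \cite{JX} for rational maps. We know of no earlier version for Kleinian groups.

Dujardin and Favre \cite{DF} conjectured that a curve with infinitely many periodic points of a H\'enon map is fixed by a reversing involution. They proved that the forward and backward Green functions are proportional on such a curve. Theorem \ref{B} contains the analogue of their conjecture for each loxodromic element of $\Gamma$. Indeed, the periodic points of one element have bounded height, so only finitely many lie in any one $\Gamma$-orbit.

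On Markov surfaces, Cantat \cite{Can} studied the Green functions of a loxodromic automorphism and its monomial form at infinity. Abboud \cite{Ab1,Ab2} constructed its invariant adelic divisors, on Markov surfaces and then on all affine surfaces. He proved that two such automorphisms with a Zariski dense set of common periodic points have the same periodic points. When $\xi$ is an eigenvector of a loxodromic element, $h_\xi$ is one of his canonical heights. Heights attached to sequences of morphisms go back to Kawaguchi \cite{Kaw}.

We use three earlier ideas. The analysis of traces along the Farey tree is Bowditch's \cite{Bow}. The passage from an equilibrium measure to its polynomial hull, in Proposition \ref{three}, follows \cite{DF,Ab2}. Comparing polar parts at infinity to turn an identity of Green functions into an algebraic relation is an idea of \cite{BD}. The series of \S\ref{sec:inf} also resemble the theta functions of \cite{GHKS}, but we use nothing from that theory.

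\subsection{Plan of the paper}
Section \ref{sec:term} fixes notation and states the results we quote. In Sections \ref{sec:tree} and \ref{sec:adelic} we construct the heights $h_\xi$ and rule out generic sequences in $S$ that are small in three directions. Section \ref{sec:inf} expands the trace functions as Laurent series at infinity and computes these series modulo $16$. Theorem \ref{Cthm} is proved in Section \ref{sec:curve}, and Theorems \ref{A} and \ref{B} in Section \ref{sec:proof}.

\section{Terminology}\label{sec:term}
\subsection{The Farey tree}
For every basis $(a,b)$ of $\Z^2$, the functions $x_{a+b}$ and $x_{a-b}$ are the two roots of
\begin{equation}\label{quad}
Z^2-x_ax_bZ+x_a^2+x_b^2=0.
\end{equation}
In particular $x_{a+b}+x_{a-b}=x_ax_b$, and each $x_\gamma$ is an integer polynomial in $x_a,x_b,x_{a+b}$.

The vertices of the \emph{Farey tree} are the triples $\{a,b,a+b\}$ and its edges are the pairs $\{a,b\}$, where vectors are taken up to sign. We write $o$ for the vertex whose traces are $x,y,z$. The group $\Gamma$ acts transitively on vertices, with finite stabilisers.

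We write $(a,b)$ for the edge $\{a,b\}$ oriented towards $\{a,b,a+b\}$. A geodesic through $(a,b)$ continues with $(a+b,b)$, in which case it \emph{drops} $a$, or with $(a,a+b)$. For a ray $(a_n,b_n)_{n\ge0}$, the cones $\R_+a_n+\R_+b_n$ decrease to a half-line $\R_+\xi$. We call $\xi$ the \emph{direction} of the ray. If $\xi$ is irrational, every vector of the ray is eventually dropped, and two rays with direction $\pm\xi$ eventually coincide. Otherwise the edges are eventually $(\gamma,b+j\gamma)$, $j\ge0$, and we say that the ray \emph{turns around} $\gamma$.

An edge $\{b,c\}$ of a geodesic is a \emph{switch} if one neighbouring edge of the geodesic contains $b$ and the other contains $c$. A ray with irrational direction has infinitely many switches. A loxodromic element translates along a line of the tree, its \emph{axis}. If its type is at most $N$, every vertex of the axis is within distance $N$ of a switch.

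\subsection{Heights and equidistribution}
For an absolute value $|\cdot|_v$, put $\eps_v=1$ if it is archimedean and $\eps_v=0$ otherwise. Sums over the places of a number field $K$ are weighted by $n_v=[K_v:\Q_v]/[K:\Q]$. For a point $\rho$ and a vertex $q$, put
\[ H_v(\rho,q)=\max_{\gamma\in q}\log^+|x_\gamma(\rho)|_v,\qquad h(\rho,q)=\sum_vn_vH_v(\rho,q),\qquad h(\rho)=h(\rho,o). \]
A sequence in a variety is \emph{generic} if each proper subvariety contains only finitely many of its terms.

We use adelic divisors on quasi-projective varieties in the sense of Yuan and Zhang. The next statement combines their height inequality, fundamental inequality and equidistribution theorem \cite[\S\S5.3--5.4]{YZ}.

\begin{thm}\label{YZ}
Let $W$ be a geometrically irreducible quasi-projective variety of dimension $d$ over a number field. Let $\overline D$ be a nef adelic divisor on $W$, of geometric degree $D^d$. At each place $v$ the measure $c_1(\overline D)^d_v$ has mass $D^d$. If $D^d>0$, then the following hold.
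\begin{enumerate}
\item Any Weil height is $O(1+h_{\overline D})$ on a dense open subset of $W$.
\item If $h_{\overline D}\to0$ along a generic sequence, its Galois orbits equidistribute to $c_1(\overline D)^d_v/D^d$ at every place $v$.
\end{enumerate}
\end{thm}

Our divisors are supported at infinity, and their Green functions $G_v$ are continuous. At an archimedean place the measure is $(dd^cG_v)^d$. On a smooth curve it is the Laplacian of $G_v$ at every place. For harmonic functions and the minimum principle on Berkovich curves, see \cite{Thu}.

\subsection{Punctured torus groups}
\begin{thm}\label{klein}\leavevmode
\begin{enumerate}
\item Every hyperbolic $M\in\SL_2(\Z)$ is the matrix of an element of $\Gamma$ that fixes a discrete faithful point \textup{(J\o rgensen, Thurston; see \cite{Ota})}.
\item The discrete faithful points form a closed subset of $S(\C)$ \textup{\cite{Chu}}.
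\item Let $\rho$ be discrete and faithful. At most two slopes are \emph{end invariants} of $\rho$, meaning rational slopes with trace $\pm2$, or irrational limits of slopes with bounded trace \textup{\cite{Bon,Min}}.
\item The systole is bounded below on a set of fibred points if and only if the set is contained in some $\Per_N$ \textup{\cite[Pivot Theorem]{Min}}.
\end{enumerate}
\end{thm}

\section{Dynamics along the Farey tree}\label{sec:tree}
\subsection{Escaping edges}
Fix a point $\rho$ of $S$ over an algebraically closed valued field. Write $x_\gamma=m_\gamma+m_\gamma^{-1}$ with $|m_\gamma|_v\ge1$, and put
\[ \ell(\gamma)=\log|m_\gamma|_v=\log^+|x_\gamma|_v+O(\eps_v). \]
Let $R_v=10$ if $v$ is archimedean and $R_v=1$ otherwise. An edge $\{a,b\}$ is \emph{large} if $|x_a|,|x_b|>R_v$.

For a large edge, $Z/(x_ax_b)$ solves $w^2-w+x_a^{-2}+x_b^{-2}=0$ by \eqref{quad}. One root $w$ is close to $1$ and the other is close to $0$. Here close means at distance $<1/10$ if $v$ is archimedean, and $<1$ otherwise. We call $(a,b)$ \emph{escaping} if it is large and $x_{a+b}/(x_ax_b)$ is close to $1$. Thus every large edge has exactly one escaping orientation.

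\begin{lem}\label{local}\leavevmode
\begin{enumerate}
\item If $(a,b)$ is escaping, so are $(a+b,b)$ and $(a,a+b)$, and $\ell(a+b)=\ell(a)+\ell(b)+O(\eps_v)$.
\item If $|x_a|\le R_v$, then $\ell(a+b)=\ell(b)+O(\eps_v)$.
\item Let $T\ge1$. Suppose that a switch and each of its two neighbouring edges carry a trace of modulus at most $T$. Then both traces of the switch have $\log^+$ at most $2\log T+O(\eps_v)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The edge $\{a,a+b\}$ is large, and $x_b/(x_ax_{a+b})$ is close to $0$. So the escaping orientation is $(a,a+b)$. The other edge is treated in the same way.

(2) Equation \eqref{quad} gives $\log^+|x_{a+b}|\le\log^+|x_b|+O(\eps_v)$, and it is symmetric in $x_b$ and $Z$.

(3) Let the three edges be $\{a,b\},\{b,c\},\{c,e\}$. If $|x_b|>T$, then $|x_a|,|x_c|\le T$, and \eqref{quad} bounds $x_b$. The same argument applies to $x_c$.
\end{proof}

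Along a geodesic of escaping edges, the larger trace of each edge increases strictly. It increases by a factor of at least $9$ if $v$ is archimedean.

\begin{lem}\label{switch}
The traces on a switch of a segment $[q,q']$ have $\log^+$ bounded by $O(H_v(\rho,q)+H_v(\rho,q')+\eps_v)$.
\end{lem}
\begin{proof}
A large edge of the segment escapes towards $q$ or $q'$, so its traces are bounded by the largest trace at that endpoint. Any other edge carries a trace of modulus at most $R_v$. Apply Lemma \ref{local}(3).
\end{proof}

\begin{cor}\label{axis}
A loxodromic element $g$ has finitely many fixed points, and they are algebraic. If $g$ has type at most $N$ and fixes $\rho$, then $H_v(\rho,q)=O_N(\eps_v)$ for every place $v$ and every vertex $q$ of the axis.
\end{cor}
\begin{proof}
The traces along the axis are periodic, so no edge of the axis is large. Lemma \ref{local}(3) bounds the traces on the switches, and hence on all vertices of the axis. The fixed locus is therefore a bounded algebraic subset of $\C^3$. It is finite, and it is defined over $\Q$.
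\end{proof}

\subsection{Dehn twists}
Let $(\gamma,b)$ be a basis, and put $y_j=x_{b+j\gamma}$ and $m=m_\gamma$. From $y_{j+1}+y_{j-1}=x_\gamma y_j$ and \eqref{quad} we get
\begin{equation}\label{twist}
y_{j+1}-m^{-1}y_j=m^j(y_1-m^{-1}y_0),\qquad (y_1-my_0)(y_1-m^{-1}y_0)=-x_\gamma^2 .
\end{equation}
If $m=\pm1$, this gives
\begin{equation}\label{par}
m^jy_j=y_0\pm2j\sqrt{-1}.
\end{equation}
It follows that $(y_j)$ is periodic if and only if $x_\gamma=2\cos\pi r$ with $r\in\Q\setminus\Z$. A nontrivial power of the Dehn twist about $\gamma$ fixes each such level set pointwise.

\section{An adelic divisor for each lamination}\label{sec:adelic}
\subsection{Construction}
For primitive $\gamma$, let $\overline\theta_\gamma$ be the pullback by $x_\gamma$ of the canonical adelic divisor of the Chebyshev polynomial $Z^2-2$. It is a nef model divisor with Green functions $\ell(\gamma)$. Put $\overline\theta_{s\gamma}=|s|\,\overline\theta_\gamma$ for real $s\neq0$.

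Let $\xi$ be irrational, and let $(a_n,b_n)$ be the ray from $o$ with direction $\xi$. Write $c_n=a_n+b_n$ and $\xi=\alpha_na_n+\beta_nb_n$. The numbers $\alpha_n,\beta_n$ are positive and tend to $0$.

\begin{prop}\label{theta}
The divisors $\alpha_n\overline\theta_{a_n}+\beta_n\overline\theta_{b_n}$ converge to a nef adelic divisor $\overline\theta_\xi$ on $S$. Its Green functions $G_{\xi,v}$ are continuous and nonnegative, and
\begin{equation}\label{approx}
G_{\xi,v}=\alpha_n\ell(a_n)+\beta_n\ell(b_n)+O\big((\alpha_n+\beta_n)(H_v(\cdot,o)+\eps_v)\big)
\end{equation}
with an absolute implied constant.
\end{prop}
\begin{proof}
We claim that $E_n=\ell(c_n)-\ell(a_n)-\ell(b_n)$ is $O(H_v(\cdot,o)+\eps_v)$. If $(a_n,b_n)$ is escaping or is not large, this follows from Lemma \ref{local}(1) or (2). Otherwise the edge escapes towards $o$, and its traces are bounded by the largest trace at $o$. This proves the claim.

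From step $n$ to step $n+1$, the function $\alpha_n\ell(a_n)+\beta_n\ell(b_n)$ changes by $\min(\alpha_n,\beta_n)E_n$. At the same step $\alpha_n+\beta_n$ decreases by $\min(\alpha_n,\beta_n)$. Summing gives convergence and \eqref{approx}, over any valued field. The functions $H_v(\cdot,o)+\eps_v$ are the Green functions of a boundary divisor for the model of $S$ in $\mathbf A^3_\Z$. So the convergence holds in the boundary topology.
\end{proof}

We write $h_\xi=\sum_vn_vG_{\xi,v}$ for the height of $\overline\theta_\xi$, and $G_\xi$ for its Green function on $S(\C)$. The function $G_\xi$ is plurisubharmonic.

\begin{lem}\label{small}
Let $\rho_n\in S(\overline\Q)$, and let $[o,q_n]$ be segments that converge to a ray with direction $\zeta$. Put $B_n=1+h(\rho_n,o)+h(\rho_n,q_n)$. Then $h_\zeta(\rho_n)/B_n\to0$. If the ray turns around $\gamma$ and $x_\gamma(\rho_n)=\pm2$ for all $n$, then $B_n\to\infty$.
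\end{lem}
\begin{proof}
Suppose that $\zeta$ is irrational. A given switch $(a_k,b_k)$ of the ray is a switch of $[o,q_n]$ for large $n$. Lemma \ref{switch} and \eqref{approx} give $h_\zeta(\rho_n)=O((\alpha_k+\beta_k)B_n)$. Let $k\to\infty$.

Suppose that the ray turns around $\gamma$. The segment $[o,q_n]$ contains the edges $(\gamma,b+j\gamma)$ for $0\le j\le J_n$, where $b$ is fixed, $J_n$ is maximal and $J_n\to\infty$. The last of these edges is a switch or ends at $q_n$. Hence $m_\gamma,y_0,y_1,y_{J_n},y_{J_n+1}$ have height $O(B_n)$. If $x_\gamma(\rho_n)=0$, then $h_\gamma(\rho_n)=0$. Otherwise \eqref{twist} gives $J_nh_\gamma(\rho_n)=O(B_n)$. If $x_\gamma(\rho_n)=\pm2$, then \eqref{par} gives $\log J_n=O(B_n)$.
\end{proof}

\subsection{Three directions}
\begin{prop}\label{three}
Consider a line through $o$ that is a limit of axes of type at most $N$, and let $\xi,\eta$ be the directions of its two ends. Let $\zeta$ be proportional to neither. Then $h_\xi+h_\eta+h_\zeta$ does not tend to $0$ along any generic sequence of $S(\overline\Q)$.
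\end{prop}
\begin{proof}
The directions $\xi,\eta$ are irrational. Put $G=G_\xi+G_\eta$.

We first find a point $\rho_*$ with $G(\rho_*)=0<G_\zeta(\rho_*)$. Take a fibred point for each approximating axis. By Corollary \ref{axis} and Theorem \ref{klein}(2), a subsequence converges to a discrete faithful point $\rho_*$ with bounded traces along the line. Then $G(\rho_*)=0$, and $\xi,\eta$ are the end invariants of $\rho_*$.

Suppose that $G_\zeta(\rho_*)=0$. If $\zeta$ is rational, its trace lies in $[-2,2]$, so it equals $\pm2$ because $\rho_*$ is discrete and faithful. If $\zeta$ is irrational, no edge of its ray escapes towards $\zeta$, by \eqref{lower} below. Only finitely many escape towards $o$, so all the remaining edges carry a trace of modulus at most $10$. In both cases $\zeta$ is a third end invariant, contrary to Theorem \ref{klein}(3).

Here is the estimate just used. Along an escaping ray, the quantity $\log|\frac9{10}x_\gamma|$ is superadditive. So if $(a,b)$ is escaping and $\xi'=\alpha a+\beta b$ is irrational with $\alpha,\beta>0$, then
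\begin{equation}\label{lower}
G_{\xi'}\ge\alpha\log|\tfrac9{10}x_a|+\beta\log|\tfrac9{10}x_b|>0 .
\end{equation}

Next fix a switch of the line, and let $H=H_\infty(\cdot,o)$. By Lemma \ref{local}(3), there is $\kappa>0$ such that at each point of $S(\C)$, the switch or one of its neighbours has both traces with $\log^+$ at least $\kappa H-O(1)$. When $H$ is large, this edge escapes towards $\xi$ or $\eta$. By \eqref{lower} we get $G\ge\kappa'H-O(1)$ with $\kappa'>0$.

Let $f$ be a continuous plurisubharmonic function on $S(\C)$ with $f=O(1+H)$ and $f\le0$ on the support of $(dd^cG)^2$. For large $A$ we have $f\le AG$ outside a compact set and on that support. By the domination principle on Stein spaces \cite{Bed}, $f\le AG$ everywhere. In particular $f(\rho_*)\le0$.

Taking $f=1$ shows that $(dd^cG)^2$ is not zero. So Theorem \ref{YZ} applies to $\overline\theta_\xi+\overline\theta_\eta$. If the three heights tend to $0$ along a generic sequence, equidistribution forces $G_\zeta=0$ on the support of $(dd^cG)^2$. Taking $f=G_\zeta$ gives a contradiction.
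\end{proof}

\section{Coordinates at infinity}\label{sec:inf}
In this section $\xi$ is irrational and $(a_n,b_n)$ is its ray.

\subsection{Limit coordinates}
Let $(a,b)$ be escaping, and put $X=m_a^{-2}$, $Y=m_b^{-2}$ and $m_{a+b}=m_am_b\Theta$. Equation \eqref{quad} becomes
\[ (\Theta-1)(\Theta-X)(\Theta-Y)(\Theta-XY)=-4XY\Theta^2 . \]
The solution close to $1$ is a convergent series $\Theta(X,Y)\in1+4XY\,\Z[[X,Y]]$, and
\begin{equation}\label{Theta}
\Theta=1-4XY+\text{terms of higher degree},\qquad
\Theta\equiv1-\frac{4XY}{(1-X)(1-Y)(1-XY)}\pmod{16}.
\end{equation}

Take a point of $S$ over a field of Laurent series $K((t))$ for which the ray is eventually escaping. For large $n$, let $u_n:\Z^2\to K((t))^\times$ be the homomorphism with $u_n(a_n)=m_{a_n}$ and $u_n(b_n)=m_{b_n}$. The quotient $u_{n+1}(\delta)/u_n(\delta)$ is a power of $\Theta(m_{a_n}^{-2},m_{b_n}^{-2})$, with exponent $O(|\delta||c_n|)$. The pole order of $m_{c_n}$ tends to infinity, so the $u_n$ converge to a homomorphism
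\[ \Z^2\to K((t))^\times,\qquad\delta\mapsto u^\delta . \]
We call $u$ the \emph{limit coordinates} of the point.

\subsection{Universal series}
Fix $n$ and carry out the same construction with indeterminates $m_{a_n},m_{b_n}$. Then $u^{a_n}/m_{a_n}$ and $u^{b_n}/m_{b_n}$ lie in $1+4XY\,\Z[[X,Y]]$. This change of variables is invertible, and
\begin{equation}\label{inverse}
m_{a_n}u^{-a_n},\ m_{b_n}u^{-b_n}\ \in\ 1+4u^{-2c_n}\,\Z[[u^{-2a_n},u^{-2b_n}]].
\end{equation}
Each $x_\gamma$ therefore becomes a Laurent series $X_\gamma$ in the symbols $u^\nu$, $\nu\in\Z^2$, with integer coefficients.

Starting the construction one step later gives the same limit coordinates. So $X_\gamma$ does not depend on $n$, and it lies in $\Z[[u^{-a_n},u^{-b_n}]][u^{a_n},u^{b_n}]$ for every $n$. At any point over $K((t))$ for which the ray is eventually escaping, we have $x_\gamma=X_\gamma(u)$. The construction is equivariant under $\GL_2(\Z)$. By \eqref{inverse} and the relations $x_{a+b}+x_{a-b}=x_ax_b$, the support of $X_\gamma$ lies in $\gamma+2\Z^2$, and $X_\gamma\equiv u^\gamma+u^{-\gamma}\pmod4$.

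For a vector $\gamma$ of the ray, put
\[ e_\gamma=\sum_\lambda|\det(\gamma,\lambda)|\,u^{-2\lambda}, \]
where $\lambda$ runs through the lattice points of the open cone spanned by $\gamma$ and $\xi$. For each $j\ge1$, the points of this cone with $|\det(\gamma,\lambda)|=j$ form a progression $\lambda_j+i\gamma$, $i\ge0$. Hence for $k\ge1$,
\begin{equation}\label{telescope}
(u^{k\gamma}-u^{-k\gamma})\,e_\gamma=\sum_{j\ge1}\ \sum_{i=0}^{k-1}j\,u^{k\gamma-2\lambda_j-2i\gamma}.
\end{equation}

\begin{prop}\label{series}\leavevmode
\begin{enumerate}
\item For every primitive $\gamma$, the support of $X_\gamma$ lies in the half-strip $[-\gamma,\gamma]-\R_+\xi$, and $u^\gamma$ has coefficient $1$.
\item If $(a,b)$ is an edge of the ray, $c=a+b$, and the next edge drops $a$, then $X_a=u^a+u^{-a}+4u^{a-2c}(1+w)$, where $w\in\Z[[u^{-a},u^{-b}]]$ has no constant term.
\item For $\gamma$ on the ray, $m_\gamma\equiv u^\gamma(1+4e_\gamma)\pmod{16}$. In particular $X_\gamma$ has infinite support.
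\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\phi$ be a real linear form that is injective on $\Z^2$, with $\phi(\xi)>0$. It is positive on $a_n$ and $b_n$ for large $n$. So each of our nonzero series has a unique term on whose exponent $\phi$ is largest. We claim that for $X_\gamma$ this term is $u^\gamma$, when the sign of $\gamma$ is chosen with $\phi(\gamma)>0$.

This holds for $a_n,b_n,c_n$. It passes from each vertex to its neighbours by the relation $X_{a+b}X_{a-b}=X_a^2+X_b^2$, whose right side has leading term $u^{2a}$ when $\phi(a)>\phi(b)>0$. This proves the claim. Thus $\phi(\nu)\le|\phi(\gamma)|$ for all $\nu$ in the support and all such $\phi$. These inequalities define the half-strip.

(2) We have $m_a=m_cm_b^{-1}\Theta^{-1}$. Apply \eqref{inverse} to the edge $(c,b)$ and use \eqref{Theta}. This gives $m_a=u^a(1+4u^{-2c}(1+w'))$, with $w'$ as in the statement. Now add $m_a^{-1}$.

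(3) Write $m_\gamma=u^\gamma(1+4w_\gamma)$. For each edge $(a,b)$ of the ray, with $c=a+b$, formula \eqref{Theta} gives
\[ w_a+w_b-w_c\equiv\sum_{i,j\ge1}\min(i,j)\,u^{-2(ia+jb)}\pmod4 . \]
The series $e_a+e_b-e_c$ equals the right side. To check this, suppose that $\xi$ lies between $c$ and $b$. The coefficient at $\lambda=ia+jb$ is $j$ when $j\le i$. It is $j-(j-i)$ when $\lambda$ lies between $c$ and $\xi$, and $i$ when $\lambda$ lies between $\xi$ and $b$.

So modulo $4$, the map $\gamma\mapsto w_\gamma-e_\gamma$ is the restriction of a homomorphism on $\Z^2$. Its values on the bases $(a_n,b_n)$ tend to $0$ as formal series, so it is zero. The last assertion follows from \eqref{telescope} with $k=1$ and $j$ odd.
\end{proof}

\subsection{Functions with a monomial polar part}
Call $\nu\in\Z^2$ \emph{positive} or \emph{negative} according to the sign of the scalar product $\nu\cdot\xi$. For a positive vector $\delta=k\gamma$, with $\gamma$ primitive and $k\ge1$, let $P_\delta=m_\gamma^k+m_\gamma^{-k}$. This is an integer polynomial in $x_\gamma$. Put $P_0=1$.

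\begin{prop}\label{faber}
Let $\delta$ be positive, and let $\Sigma_\delta$ be the set of $\nu\in\delta+2\Z^2$ with $|\det(\nu,\xi)|\le|\det(\delta,\xi)|$.
\begin{enumerate}
\item There is a unique integer combination $F_\delta$ of the $P_\nu$, with $\nu\in\Sigma_\delta$ positive or zero, whose series is $u^\delta$ plus terms with negative exponents in $\Sigma_\delta$.
\item Let $\delta=k\gamma$ with $\gamma$ on the ray and $k\ge2$. Then the vectors $(\delta-\nu)/2$, for $\nu$ in the support of $F_\delta$, generate $\Z^2$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Proposition \ref{series}(1), the series of $P_\delta$ is $u^\delta$ plus terms with $\nu\in\Sigma_\delta$ and $\nu\cdot\xi<\delta\cdot\xi$. Only finitely many such $\nu$ are positive or zero, and $\Sigma_\nu\subset\Sigma_\delta$ for each of them. So $F_\delta$ is the solution of a finite unitriangular system. Modulo $4$ we have $F_\delta\equiv P_\delta\equiv u^\delta+u^{-\delta}$.

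(2) We work with $2$-adic coefficients. Since $(1+4w)^{\pm k}\equiv1\pm4kw\pmod{8k}$, Proposition \ref{series}(3) gives
\[ P_\delta\equiv u^\delta+u^{-\delta}+4k(u^\delta-u^{-\delta})e_\gamma\pmod{8k}. \]
We obtain $F_\delta$ from $P_\delta$ by subtracting a constant and finitely many multiples of functions $F_\nu$, with coefficients divisible by $4k$. Each $F_\nu$ is a Laurent polynomial modulo $2$. So $F_\delta$ and $P_\delta$ agree modulo $8k$ except in finitely many terms.

By \eqref{telescope}, the support of $F_\delta$ contains $\delta-2\lambda_j$ and $\delta-2(\lambda_j+\gamma)$ for every large odd $j$. The vectors $\lambda_j$, $\lambda_j+\gamma$ and $\lambda_{j+2}$ generate $\Z^2$.
\end{proof}

When $|\det(\delta,\xi)|$ is small, the nonzero vectors of $\Sigma_\delta$ are long and nearly parallel to $\xi$. Any given linear form that is positive on $\xi$ then defines the same signs on $\Sigma_\delta$ as the scalar product.

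\section{Small points on a curve}\label{sec:curve}
\subsection{Branches at infinity}
Let $C\subset S$ be an irreducible curve over $\overline\Q$. We work on its normalisation, with smooth completion $\overline C$, and call the points at infinity \emph{branches}. Choose a number field $K$ over which $C$, each branch $\sigma$, and a local parameter $t\in K(C)$ at each branch are defined. Every branch gives a point of $S$ over $K((t))$.

\begin{lem}\label{branch}
Let $\xi$ be irrational. At every branch $\sigma$ the ray of $\xi$ is eventually escaping. Let $u_\sigma$ be the limit coordinates and put $\phi_\sigma(\delta)=-\ord_\sigma u_\sigma^\delta$. Then $\phi_\sigma(\xi)>0$, and $\overline\theta_\xi$ has degree $\sum_\sigma\phi_\sigma(\xi)$ on $C$. At each place $v$, the series $u_\sigma^\delta$ converge on a punctured disc, where
\[ G_{\xi,v}=\log|u_\sigma^\xi|_v . \]
\end{lem}
Here and below, $\log|u^\delta|$ and $\dlog u^\delta$ are extended linearly to real $\delta$.
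\begin{proof}
Pole orders are integers, so only finitely many edges of the ray escape towards $o$. Take a later edge $(a,b)$ that is not escaping. It is not large, so we may suppose that $x_a$ has no pole. Then $x_b$ has a pole, since otherwise no trace would have one. By Lemma \ref{local}(2), all the $x_{b+ja}$ have poles. When the ray drops $a$, it reaches a large edge that escapes away from $a$.

For large $n$, the form $\phi_\sigma$ gives the pole orders of $x_{a_n}$ and $x_{b_n}$. This proves the assertions on $\phi_\sigma(\xi)$ and on the degree.

On a small punctured disc, a fixed edge of the ray is escaping with very large traces. There $\log|m_{c_n}|_v\ge\kappa|c_n|$ for some $\kappa>0$ and all large $n$. The sum $\sum_n|c_n|e^{-\kappa|c_n|}$ converges, so the product defining $u_\sigma^\delta$ converges uniformly. Finally $\log|u_n(\xi)|_v=\alpha_n\ell(a_n)+\beta_n\ell(b_n)$, which tends to $G_{\xi,v}$.
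\end{proof}

The kernel of $\phi_\sigma$ is a rational line, and $\xi$ is irrational. Hence:
\begin{equation}\label{inj}
\parbox{0.85\textwidth}{for each lattice $\Lambda\subset\Q^2$, the form $\phi_\sigma$ is injective on $\{\nu\in\Lambda:|\det(\nu,\xi)|\le\eps\}$ when $\eps$ is small enough.}
\end{equation}

\subsection{Two transcendence lemmas}
\begin{lem}\label{wronski}
At no branch $\sigma$ are all the forms $\dlog u_\sigma^\delta$ rational differentials on $\overline C$.
\end{lem}
\begin{proof}
Suppose that they are. Let $\gamma$ be the shorter vector of an edge far along the ray. Then $|\det(\gamma,\xi)|=O(1/|\gamma|)$, and $x_\gamma$ has degree $O(|\gamma|)$ on $\overline C$.

By Proposition \ref{series}, the support of $X_\gamma$ is infinite. It consists of $\pm\gamma$ and, for each $j\ge1$, at most one vector $\nu$ with $|\det(\gamma,\nu)|=2j$. Such a vector has the form $s\gamma-2j\xi/|\det(\gamma,\xi)|$ with $|s|\le1$. Therefore
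\[ \ord_\sigma u_\sigma^\nu\ge\kappa j|\gamma|-O(|\gamma|), \]
with $\kappa>0$ independent of $\gamma$ and $j$.

Let $\nu_1,\dots,\nu_k$ be the first $k$ vectors of the support, in order of increasing $j$. Take the Wronskian of $u_\sigma^{\nu_1},\dots,u_\sigma^{\nu_k},x_\gamma$ with respect to $d/dt$, and divide it by $u_\sigma^{\nu_1+\dots+\nu_k}$. By assumption the result $\mathcal W$ is a rational function on $\overline C$. Its polar divisor is bounded by that of $x_\gamma$ plus a divisor depending only on $k$.

In the last column we may replace $x_\gamma$ by the sum of the remaining terms of $X_\gamma(u_\sigma)$. By \eqref{inj}, this sum is nonzero, and the $k+1$ series have distinct orders. Hence $\mathcal W\ne0$, and
\[ \kappa(k-1)|\gamma|-O(|\gamma|)-O_k(1)\le\ord_\sigma\mathcal W\le O(|\gamma|)+O_k(1). \]
The constants in $O(|\gamma|)$ do not depend on $k$. Choosing $k$ large and then letting $|\gamma|\to\infty$ gives a contradiction.
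\end{proof}

\begin{lem}\label{modp}
There is no rational linear form $\phi$ such that, at every branch $\sigma$, one has $\dlog u_\sigma^\delta=\phi(\delta)\,\omega_\sigma$ for all $\delta$, with $\omega_\sigma\in K((t))\,dt$.
\end{lem}
\begin{proof}
We may suppose that $\phi(\Z^2)=\Z$. Then $\omega_\sigma$ has a simple pole with a nonzero integer residue, and $\phi_\sigma$ is a multiple of $\phi$. Choose the sign so that $\phi(\xi)>0$. For large $n$ the integers $\phi(a_n)$ and $\phi(b_n)$ are positive and coprime, and their sum $\phi(c_n)$ tends to infinity. By Mahler's theorem on the unit equation over $\Q$ \cite{Mah}, infinitely many primes $p$ divide $\phi(a)$ for some vector $a$ of the ray.

Take such a prime $p$, large, and a prime $\mathfrak p$ of $K$ above it. We may assume the following.
\begin{itemize}
\item $\overline C$ has good reduction, and the reductions of $x,y,z$ have poles only at the branches.
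\item Each $t$ reduces to a local parameter.
\item The $u_\sigma^\delta$ have $\mathfrak p$-integral coefficients and unit leading coefficients.
\item $p$ is odd and divides no residue of an $\omega_\sigma$.
\end{itemize}
The third condition holds for almost all $\mathfrak p$ because it does for the $m_{a_n},m_{b_n}$ of one escaping edge, and $\Theta$ has integer coefficients.

Let $c$ be as in Proposition \ref{series}(2). Since $p\mid\phi(a)$, the differentials of $u_\sigma^{\pm a}$ vanish modulo $\mathfrak p$. At every branch we get
\[ dx_a\equiv\big(-8\phi(c)\,u_\sigma^{a-2c}+\text{terms of higher order}\big)\,\omega_\sigma\pmod{\mathfrak p}. \]
We have $p\nmid\phi(c)$, because $(a,c)$ is a basis. Also $\ord_\sigma u_\sigma^{a-2c}\ge\phi(a)\ge p$. So the reduction of $dx_a$ is a nonzero regular differential with a zero of order at least $p-1$. This is impossible when $p$ exceeds twice the genus of $\overline C$.
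\end{proof}

\subsection{Comparison of Green functions}
The next lemma exploits identities that hold at all archimedean places with the same real coefficients.

\begin{lem}\label{galois}
Let $r\in\R^s$ and $e\in K^s$. Suppose that $\sum_ir_i\tau(e_i)=0$ for every embedding $\tau:K\to\C$. Then $e$ is a $K$-linear combination of vectors $q\in\Q^s$ with $\sum_ir_iq_i=0$.
\end{lem}
\begin{proof}
Multiply by $\tau(w)$, for $w\in K$, and sum over $\tau$. This shows that $(\operatorname{Tr}_{K/\Q}(we_i))_i$ is such a vector $q$. Now expand $e$ using dual bases for the trace form.
\end{proof}

We now assume the hypotheses of Theorem \ref{Cthm}. If $\eta$ is a multiple of a primitive vector $\gamma$, we also assume that $x_\gamma$ is not constant on $C$, and we look for a contradiction. Rescale $\eta$ so that $\overline\theta_\xi$ and $\overline\theta_\eta$ have the same positive degree on $C$.

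Let $u'_\sigma$ and $\phi'_\sigma$ be the objects of Lemma \ref{branch} for $\eta$. In the rational case we take $\eta$ to be a positive multiple of $\gamma$ and define them only on multiples of $\gamma$. We put $u'^{\gamma}_\sigma=m_\gamma$ if $x_\gamma$ has a pole at $\sigma$, and $\phi'_\sigma=0$ if it does not.

\begin{prop}\label{equal}
At every branch $\sigma$ we have $\dlog u_\sigma^\xi=\dlog u'^{\eta}_\sigma$ for every complex embedding of $K$. Moreover $G_{\xi,v}-G_{\eta,v}$ tends to $0$ at $\sigma$ for every place $v$.
\end{prop}
\begin{proof}
By Theorem \ref{YZ}, $G_{\xi,v}$ and $G_{\eta,v}$ have the same Laplacian on $C$. Both vanish on its support $E_v$, because they are nonnegative and their averages over the Galois orbits tend to $0$. By Lemma \ref{branch}, $E_v$ avoids a neighbourhood of the branches.

Let $s$ be the minimum of the ratios $\phi_\sigma(\xi)/\phi'_\sigma(\eta)\in(0,\infty]$. As the degrees agree, $s\le1$, with equality only if all the ratios equal $1$. The function $f_v=G_{\xi,v}-sG_{\eta,v}$ vanishes on $E_v$ and is harmonic elsewhere on $C$. At each branch it either extends harmonically or tends to $+\infty$. By the minimum principle, $f_v\ge0$.

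Let $\sigma$ be a branch where the minimum $s$ is attained. By Lemma \ref{branch}, $f_v(\sigma)$ is a fixed real linear combination of the numbers $\log|\kappa|_v$, where $\kappa\in K^\times$ runs through the leading coefficients of the coordinates $u_\sigma,u'_\sigma$. The product formula gives $\sum_vn_vf_v(\sigma)=0$. Hence $f_v(\sigma)=0$ for all $v$. At the archimedean places the minimum principle then shows that $f_v$ vanishes near $\sigma$. This proves the proposition if $s=1$.

Suppose that $s<1$. Near $\sigma$, at every complex embedding, $G_\xi$ is a nonzero multiple of $G_\xi-G_\eta$. The latter function is harmonic on $C$ with logarithmic singularities at the branches. So $\dlog u_\sigma^\xi$ lies in $V\otimes_\tau\C$ for each $\tau$, where $V\subset K((t))\,dt$ is the finite-dimensional space of differentials on $\overline C$ with at most simple poles at the branches.

Take a finite $K$-linear combination of Laurent coefficients that vanishes on $V$, and evaluate it on $\dlog u_\sigma^{(1,0)}$ and $\dlog u_\sigma^{(0,1)}$. Since $\xi$ is irrational, Lemma \ref{galois} shows that both values are zero. So both forms lie in $V$, contrary to Lemma \ref{wronski}.
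\end{proof}

\subsection{Proof of Theorem \ref{Cthm}}
Let $\mathcal R$ be the space of pairs $(\phi,\phi')$ of rational linear forms with $\phi(\xi)=\phi'(\eta)$. In the rational case $\phi'$ is a form on $\Q\gamma$. Since $\xi$ is irrational, $\phi$ is determined by $\phi'$. We apply Lemma \ref{galois} to each Laurent coefficient of the identity in Proposition \ref{equal}. This gives
\[ (\dlog u_\sigma,\dlog u'_\sigma)\in\mathcal R\otimes_\Q K((t))\,dt\qquad\text{for every branch }\sigma. \]
By Lemma \ref{modp}, $\dim\mathcal R=2$. This is impossible in the rational case, which proves (2).

So $\eta$ is irrational, and $\mathcal R=\{(\phi,\phi\circ M)\}$ for some $M\in\GL_2(\Q)$ with $M\eta=\xi$. For $\delta\in\Lambda_0=\Z^2\cap M^{-1}\Z^2$ we obtain
\begin{equation}\label{chi}
u'^{\delta}_\sigma=\chi_\sigma(\delta)\,u_\sigma^{M\delta},
\end{equation}
where $\chi_\sigma:\Lambda_0\to K^\times$ is a homomorphism. By Proposition \ref{equal}, the element $\chi_\sigma(\eta)\in K^\times\otimes\R$ has absolute value $1$ at every place. It is therefore trivial, by Dirichlet's unit theorem. As $\eta$ is irrational, $\chi_\sigma$ has finite order.

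Choose $k\ge2$ such that $M^{-1}(k\Z^2)$ lies in $\Lambda_0$ and in the kernel of every $\chi_\sigma$. Let $\gamma$ be far along the ray of $\xi$, and put $\delta=k\gamma$ and $\delta'=M^{-1}\delta$. Let $F_\delta$ and $F'_{\delta'}$ be the regular functions given by Proposition \ref{faber} for $\xi$ and for $\eta$. The numbers $\det(\delta,\xi)$ and $\det(\delta',\eta)$ are as small as we wish. So at every branch, both functions equal $u_\sigma^\delta$ plus a series vanishing at $\sigma$. Their difference is regular on $\overline C$ and vanishes at the branches. Hence
\[ F_\delta=F'_{\delta'}\quad\text{on }C. \]

Fix a branch $\sigma$, and write this identity as $\sum_\nu f_\nu u_\sigma^\nu=\sum_{\nu'}f'_{\nu'}u'^{\nu'}_\sigma$. The terms have orders $-\phi_\sigma(\nu)$ and $-\phi_\sigma(M\nu')$. By \eqref{inj} for the lattice $\Z^2+M\Z^2$, the orders on each side are distinct, and equal orders force $\nu=M\nu'$. By \eqref{chi}, the two terms of lowest order are then proportional, so they cancel exactly. Repeating the argument, we find that $M$ maps the support of $F'_{\delta'}$ onto that of $F_\delta$, and that
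\begin{equation}\label{coef}
f_{M\nu'}=\chi_\sigma(\nu')f'_{\nu'}
\end{equation}
on this support.

In particular the support of $F_\delta$ lies in $\delta+2M\Z^2$. Proposition \ref{faber}(2) gives $\Z^2\subset M\Z^2$. Exchanging $\xi$ and $\eta$ gives the opposite inclusion, so $M\in\GL_2(\Z)$.

The universal series for $\eta$ and for $\xi$ now correspond under $M$. By uniqueness in Proposition \ref{faber}(1), $f_{M\nu'}=f'_{\nu'}$. So \eqref{coef} shows that $\chi_\sigma=1$ on the support of $F'_{\delta'}$, and Proposition \ref{faber}(2) gives $\chi_\sigma^2=1$. The universal series of $x_a$ is supported in $a+2\Z^2$, so \eqref{chi} yields
\[ x_a=\chi_\sigma(a)\,x_{Ma}\qquad\text{for every primitive }a. \]
This holds on the branch $\sigma$, hence on $C$. Thus $(M,\chi_\sigma)\in\Gamma$ fixes $C$ pointwise. \qed

\section{Periodic points and Earle slices}\label{sec:proof}
\subsection{Fixed curves}
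\begin{lem}\label{fixed}
An irreducible curve fixed pointwise by a nontrivial element $(M,\chi)$ of $\Gamma$ is one of the curves listed in Theorem \ref{B}.
\end{lem}
\begin{proof}
We may suppose that no $x_\gamma$ vanishes identically on the curve, since this is the case $r=1/2$. Then $M$ is not the identity. It is not loxodromic, by Corollary \ref{axis}. If it is a nontrivial power of the twist about $\gamma$, the sequence $(y_j)$ of \eqref{twist} is periodic at each point, so $x_\gamma=2\cos\pi r$ with $r\in\Q\setminus\Z$.

Otherwise $M$ has finite order, and there are four cases up to conjugation. The rotation of order $3$ forces $x^2=y^2=z^2$. The rotation of order $2$ forces $x^2=y^2$ and $2z=xy$. These two loci are finite. The reflection exchanging $(1,0)$ and $(0,1)$ forces $x=\pm y$. The reflection $J=\operatorname{diag}(1,-1)$ forces $\chi=1$ and $2z=xy$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
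Let $\rho_n\in C\cap\Per_N$ be pairwise inequivalent. These points are algebraic, so $C$ is defined over $\overline\Q$. By an \emph{axis of a point} we mean the axis of a loxodromic element of type at most $N$ that fixes it.

Among all points of $C$ equivalent to $\rho_n$ and all their axes, choose a pair with the axis closest to $o$. We still call the point $\rho_n$. Let $A_n$ be the axis, $q_n$ its vertex nearest to $o$, and $D_n=d(o,q_n)$. Choose $g_n\in\Gamma$ with $g_nq_n=o$, and put $\rho'_n=g_n\rho_n$.

The points $\rho'_n$ are distinct. After passing to a subsequence, they are generic in an irreducible subvariety $W\subset S$ of positive dimension. We may also assume that the lines $g_nA_n$ converge to a line through $o$. The directions $\xi,\eta$ of its ends are irrational and not proportional. By Corollary \ref{axis} and Lemma \ref{small},
\[ h(\rho'_n)=O(1),\qquad h_\xi(\rho'_n)\to0,\qquad h_\eta(\rho'_n)\to0. \]

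If $D_n$ is bounded along a subsequence, we may take $g_n=g$ constant, and then $W=gC$. Theorem \ref{Cthm} and Lemma \ref{fixed} finish the proof. We assume from now on that $D_n\to\infty$, and derive a contradiction.

\emph{Step 1: $h(\rho_n)$ is bounded along a subsequence.} We may assume that $[o,q_n]$ converges to a ray, with direction $\zeta_0$. Suppose that the ray turns around a vector $\gamma$ such that $x_\gamma$ is constant on $C$. Then a nontrivial power of the twist about $\gamma$ preserves $C$, and it translates the line formed by the edges containing $\gamma$. A suitable power $T$ of it satisfies $d(T^{-1}o,q_n)<D_n$ for large $n$. The point $T\rho_n\in C$ and its axis $TA_n$ contradict minimality.

So $\overline\theta_{\zeta_0}$ has positive degree on $C$, by Lemma \ref{branch} in the irrational case. Theorem \ref{YZ}(1) gives $h(\rho_n)=O(1+h_{\zeta_0}(\rho_n))$. Lemma \ref{small} gives $h_{\zeta_0}(\rho_n)/(1+h(\rho_n))\to0$. Hence $h(\rho_n)$ is bounded.

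\emph{Step 2: a third direction.} We may assume that the segments $[o,g_no]$ converge to a ray, with direction $\zeta$. This ray meets the limit line only at $o$, so $\zeta$ is proportional to neither $\xi$ nor $\eta$. The heights $h(\rho'_n,g_no)=h(\rho_n)$ are bounded, so $h_\zeta(\rho'_n)\to0$ by Lemma \ref{small}. By Proposition \ref{three}, $W$ is a curve.

\emph{Step 3: a closer axis.} We claim that some $g\in\Gamma$ fixes $W$ pointwise and satisfies
\[ d(gg_nA_n,\,g_no)<D_n\qquad\text{for large }n. \]

If $\zeta$ is irrational, Theorem \ref{Cthm}(1) gives $g$ fixing $W$ pointwise and sending $\R\xi$ to $\R\zeta$. The image under $g$ of the limit line then contains a tail of the ray of $\zeta$. So for large $n$, the line $gg_nA_n$ meets $[o,g_no]$ at a vertex other than $o$.

If the ray turns around $\gamma$, Theorem \ref{Cthm}(2) shows that $x_\gamma$ is constant on $W$. Since $h_\gamma(\rho'_n)\to0$, the number $m_\gamma$ is a root of unity. It is not $\pm1$, by the last assertion of Lemma \ref{small}. So a nontrivial power of the twist about $\gamma$ fixes $W$ pointwise. A suitable power $g$ of it satisfies $d(go,g_no)<D_n$ for large $n$, and $go\in gg_nA_n$. This proves the claim.

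The element $g_n^{-1}gg_n$ fixes $\rho_n$. Hence $g_n^{-1}gg_nA_n$ is an axis of $\rho_n$, and its distance to $o$ is less than $D_n$. This contradicts minimality. \qed

\subsection{Proof of Theorem \ref{A}}
Assume (1). By Theorem \ref{klein}(4), Theorem \ref{B} applies to $C$. A curve $\{x_\gamma=2\cos\pi r\}$ with $r\in\Q\setminus\Z$ contains no faithful point, so $C$ is an Earle slice.

For the converse, let $w$ be a palindrome in $\mathsf L$ and $\mathsf R$ that contains both letters and has all exponents at most $2$. Then $JwJ=w^{-1}$, and the reflection $J\mathsf R$ conjugates $w\mathsf R$ to its inverse. The matrices $J$ and $J\mathsf R$ represent the two conjugacy classes of reflections in $\PGL_2(\Z)$.

Let $(M,\Phi)$ be $(J,w)$ or $(J\mathsf R,w\mathsf R)$. Acting by $M$ on the fibre and reversing the base circle defines an orientation-preserving homeomorphism of the bundle with monodromy $\Phi$. By Mostow rigidity, a fibred point of $\Phi$ is fixed by $(M,\chi)$ for some $\chi$. Its traces are nonzero. So, as in Lemma \ref{fixed}, it lies on one of finitely many Earle slices that depend only on $M$. These slices are equivalent to $\{2z=xy\}$ if $M=J$, and to $\{x=y\}$ if $M=J\mathsf R$.

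The types of the monodromies $\Phi$ are bounded, so the systoles are bounded below. A fibred point determines its axis through its end invariants, and the periodic words $\Phi\Phi\Phi\cdots$ have arbitrarily large minimal period as $w$ varies. We therefore get infinitely many inequivalent points on one slice of each kind. Applying $\Gamma$ gives (1) for every Earle slice. \qed

\end{document}
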